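\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SM}{\overline{\mathcal{M}}_g}
\newcommand{\Mb}{\overline{M}_g}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
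\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\git}{/\!\!/}

\begin{document}
\title[The hyperelliptic flip and its successors]{The Hyperelliptic Flip and its Successors in the Hassett--Keel Program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The log canonical model $\Mb(\alpha)$ contains $M_g$ until $\alpha$ reaches $\frac{3g+8}{8g+4}$, where the hyperelliptic locus is contracted. We give a modular description of the resulting flip in every genus $g\geq 4$, and determine the curves on both sides of it. More generally, for $h\leq g/7$, we show that the locus of double covers of curves of genus $h$ is flipped at $\alpha=\frac{3g-11h+8}{8g-12h+4}$; when $h\geq1$, it is replaced by the locus of ribbons on curves of genus $h$. Above an explicit value of $\alpha$, which tends to $4/15$ as $g$ grows, no other smooth curve is affected by the program.
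\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\emph{Notation: We work over $\CC$ and fix $g\geq4$. Curves are proper of pure dimension one, and are allowed to be non-reduced. We write $\cU_g$ for the stack of Gorenstein curves $C$ with $h^0(\cO_C)=1$, $h^1(\cO_C)=g$ and $\omega_C$ ample. The parameter $\alpha$ is a rational number in $[0,1]$.}

\subsection{Statement of main result}\label{S:Main}

The Hassett--Keel program asks for modular interpretations of the log canonical models
\[
\Mb(\alpha):=\Proj\bigoplus_{m\geq0}H^0\bigl(\SM,\lfloor m(K_{\SM}+\alpha\delta)\rfloor\bigr).
\]
In the formulation of Alper, Fedorchuk and Smyth \cite{AFS2}, each $\Mb(\alpha)$ should be the good moduli space of an open substack of $\cU_g$. In arbitrary genus, the literature establishes this for $\alpha>2/3-\epsilon$ \cite{HH1,HH2,AFSW}; see \cite{TV} for a recent account. All of these steps take place in the boundary. The interior $M_g$ remains an open subset of $\Mb(\alpha)$ for $\alpha>\frac{3g+8}{8g+4}$, and at this value the hyperelliptic locus is contracted \cite{CH,CLV}. Fedorchuk and Smyth \cite{FS} posed the first half of the following question.

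\begin{problem}
Which curves replace the hyperelliptic curves at $\alpha=\frac{3g+8}{8g+4}$? Which smooth curves are removed after that, and what replaces them?
\end{problem}

Canonical curves approaching the hyperelliptic locus converge to ribbons \cite{Fong}. Following a suggestion of Harris, the candidates proposed in \cite{FS} are ribbons, together with curves having an $A_{2g}$ or $A_{2g+1}$ singularity. In genus three the hyperelliptic locus is a divisor, and its contraction is described in \cite{HL}. In genus four the flip was constructed by Ascher, DeVleming, Liu and Wang \cite{ADLW}, building on \cite{CJL}. They also prove, for every $g$, that the split rational ribbon has a smooth neighborhood in $\cU_g$ whose good moduli space is open in the Chow quotient of canonical curves, and they expect that variation of GIT on this neighborhood yields the hyperelliptic flip in all genera.

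We prove that the flip is indeed given by variation of GIT at the split ribbon, and that it is the first of a sequence of flips indexed by the genus of the underlying reduced curve.

\begin{definition}[Double covers and ribbons]\label{D:Ribbon}
Let $Y$ be a smooth curve of genus $h$, let $N$ be a line bundle of degree $g+1-2h>0$ on $Y$, and let $y$ be the fiber coordinate on the total space of $N$.
\begin{enumerate}
\item The \emph{double cover} associated to $f\in H^0(Y,N^2)$ is the curve $y^2=f$.
\item The \emph{ribbon} associated to $e\in H^1(Y,T_Y\otimes N^{-1})$ is the square-zero extension of $Y$ by $N^{-1}$ with class $e$ \cite{BE}.
\item The \emph{split ribbon} $R(Y,N)$ is the curve $y^2=0$, which is the case $f=0$ of (1) and the case $e=0$ of (2). We say that it has \emph{type} $h$.
\end{enumerate}
\end{definition}

All of these curves belong to $\cU_g$. Let $B_h\subset M_g$ be the locus of smooth double covers of curves of genus $h$, and set
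\[
\alpha_h:=\frac{3g-11h+8}{8g-12h+4},\qquad \alpha_*:=\frac{4g^2+22g-4}{15g^2+11g-2}.
\]
Thus $\alpha_0=\frac{3g+8}{8g+4}$ and $\alpha_1=\frac38$. One more class of curves is needed when $h=0$.

\begin{definition}[Weierstrass $A_{2k}$-curve]
A \emph{Weierstrass $A_{2k}$-curve} is an integral curve whose only singularity is of type $A_{2k}$ $(y^2=x^{2k+1})$, and whose normalization is a double cover of $\PP^1$ ramified at the preimage of the singular point. The involution is not required to descend to the singular curve.
\end{definition}

By \cite{BCHM}, there are morphisms $\Mb(\alpha_h\pm\epsilon)\to\Mb(\alpha_h)$ for $0<\epsilon\ll1$ and $h\leq g/7$. Our main result describes them near the image of $B_h$.

\begin{theorem}[Flip of the locus of double covers]\label{T:Main}
Suppose $0\leq h\leq g/7$. There exist a smooth open substack $\cW\subset\cU_g$ containing the split ribbons of type $h$ as closed points, an open subscheme $W\subset\Mb(\alpha_h)$, and a commutative diagram
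\[
\xymatrix{
\cW^+\ar@{^{(}->}[r]\ar[d]&\cW\ar[d]&\cW^-\ar@{_{(}->}[l]\ar[d]\\
W^+\ar[r]&W&W^-\ar[l]
}
\]
in which $W^\pm$ is the preimage of $W$ in $\Mb(\alpha_h\pm\epsilon)$, the upper arrows are open immersions, and the vertical arrows are good moduli spaces. Let $R=R(Y,N)$ be a split ribbon of type $h$, let $w\in W$ be its image, and let $E^\pm\subset W^\pm$ be the reduced fibers over $w$.
\begin{enumerate}
\item \'Etale locally at $w$, the bottom row is the variation of GIT for the action of $\Aut(R)$ on the space of first-order deformations of $R$, with respect to the characters $\pm\lambda|_R$. Both morphisms are small near $w$.
\item If $h\geq1$, then
\[
E^+=\PP H^0(Y,N^2)/\Gamma,\qquad E^-=\PP H^1(Y,T_Y\otimes N^{-1})/\Gamma,
\]
where $\Gamma$ is the finite group of automorphisms of $Y$ preserving the class of $N$. These fibers parametrize the reduced double covers and the non-split ribbons respectively.
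\item If $h=0$, the irreducible components of $E^+$ are the GIT quotient of binary forms of degree $2g+2$, which parametrizes double covers of $\PP^1$, and one component $E_k$ for each integer $2\leq k<g/2$. The irreducible components of $E^-$ are one component $E_k$ for each integer $(g+1)/2<k\leq g-1$. In both cases $\dim E_k=2g-2-k$, and a general point of $E_k$ is a Weierstrass $A_{2k}$-curve. The ribbons in $E^-$ form a closed subset of $E_{g-1}$, isomorphic to the GIT quotient of binary forms of degree $g-3$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Theorem \ref{T:Construction} and Section \ref{S:Fibers}.
\end{proof}

The second theorem says that, down to $\alpha_*$, nothing else happens to smooth curves.

\begin{theorem}[Classification of the flips meeting $M_g$]\label{T:Classification}
Suppose $\alpha>\alpha_*$. Then every $h$ with $B_h\neq\emptyset$ and $\alpha_h\geq\alpha$ satisfies $h<g/9$, and:
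\begin{enumerate}
\item The stable base locus of $K_{\SM}+\alpha\delta$ meets $M_g$ in $\bigcup_{\alpha_h>\alpha}B_h$.
\item The map $\Mb\dashrightarrow\Mb(\alpha)$ is an open immersion on $M_g\setminus\bigcup_{\alpha_h\geq\alpha}B_h$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{S:Classification}.
\end{proof}

\begin{remark}
Theorem \ref{T:Main} concerns Zariski-open subsets of the log canonical models. It does not give a modular interpretation of all of $\Mb(\alpha_h)$, and its proof requires no knowledge of the flips which take place in the boundary for $\alpha>\alpha_h$.
\end{remark}

\begin{example}[The hyperelliptic flip in low genus]
For $g=4$ we have $\alpha_0=5/9$. The fiber $E^+$ is the quotient of binary forms of degree ten, and $E^-=E_3$ is a threefold whose general point has an $A_6$ singularity, in agreement with \cite{ADLW}. For $g=6$ we have $\alpha_0=1/2$, and both fibers are reducible. The hyperelliptic curves are removed together with an eight-dimensional family of $A_4$-curves, and they are replaced by a six-dimensional family of $A_8$-curves and a five-dimensional family of $A_{10}$-curves. In no genus do the candidates of \cite{FS} fill out a component of $E^-$.
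\end{example}

\begin{example}[The bielliptic flip]
For every $g\geq7$, the bielliptic locus is flipped at $\alpha=3/8$. It is contracted onto a one-parameter family of split elliptic ribbons, with fibers $\PP^{2g-3}/\Gamma$. These are replaced by the spaces $\PP^{g-2}/\Gamma$ of non-split ribbons on a fixed elliptic curve. Earlier evidence for this flip is Barja's slope bound \cite{Barja} and the instability of low-degree Hilbert points of bielliptic curves \cite{AFS1}.
\end{example}

\subsection{Consequences of main result}

We record two consequences, one for the critical values of the program and one for slopes of families of curves.

\begin{corollary}
The Hassett--Keel program in genus $g$ has at least $\lfloor g/7\rfloor$ critical values in $[5/22,3/8]$. As $g$ varies, the critical values are dense in this interval.
\end{corollary}
\begin{proof}
The fibers $E^+$ have positive dimension, so $\alpha_h$ is critical for $1\leq h\leq g/7$. If $g\to\infty$ and $h/g\to x\in[0,1/7]$, then $\alpha_h\to\frac{3-11x}{8-12x}$.
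\end{proof}

\begin{corollary}
Consider a family of stable curves of genus $g$ over a complete irreducible curve, and let $C$ be any one smooth fiber. If $[C]\in B_h$ with $h\leq g/7$, then $\deg\kappa\geq\frac{4(g-1)}{g-h}\deg\lambda$. If $[C]$ lies in no such $B_h$, then $\deg\kappa\geq\frac{(g-1)(9g-2)}{2g^2}\deg\lambda$.
\end{corollary}
\begin{proof}
By Theorem \ref{T:Construction} in the first case and Proposition \ref{P:Smooth} in the second, a multiple of the relevant divisor has a section which does not vanish at $[C]$.
\end{proof}

For families all of whose fibers are double covers, the first inequality is due to Cornalba and Stoppino \cite{CS}, in a larger range of $h$. The number $\alpha_h$ is the value of $\alpha$ corresponding to their bound.

\subsection{Outline of proof}

In Section \ref{S:Prelim}, we show that $\cU_g$ is smooth at a split ribbon, and that it agrees there with $\SM$ in codimension one. We also estimate the Hilbert--Mumford weights of Chow points and second Hilbert points. The Chow estimate is Gieseker's. The idea of combining an estimate of this kind (in the form used by Xiao \cite{Xiao}) with the second multiplication map comes from the work of Lu and Zuo on slopes of fibered surfaces \cite{LZ}.

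In Section \ref{S:Construction}, we introduce \emph{charts}. A chart is a GIT problem whose polarization is $K_{\SM}+\alpha\delta$ and whose invariants extend over $\SM$. We make no attempt to find all of its semistable points. A single polystable curve is enough to identify an open subset of the quotient with an open subset of $\Mb(\alpha)$, and to compute $\Mb(\alpha\pm\epsilon)$ over it (Proposition \ref{P:Chart}). For $h=0$ we use the bicanonical Hilbert point together with the map $\Sym^2H^0(\omega)\to H^0(\omega^2)$. For $h\geq1$ we use the Chow point together with the second Hilbert point of the canonical model. In both cases, automorphisms of the ribbon cut down the set of one-parameter subgroups to be tested, as in \cite{MS,AFS1}.

In Section \ref{S:Fibers}, we read off the fibers from a Luna slice. The description of a flip by variation of GIT on a deformation space follows the method of \cite{AFSW}. In Section \ref{S:Classification}, we prove that all remaining smooth curves are stable in a chart for $\alpha_*$.

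\subsection{Notation}\label{S:Notation}

The stack $\cU_g$ is open in the stack of all curves, so it is algebraic and locally of finite type \cite[Theorem B.1]{Smyth}. For good moduli spaces we refer to \cite{Alper}. Line bundles on stacks are written additively. If $\pi$ is the universal curve, we set $\lambda_m:=\det R\pi_*\omega^m$, $\lambda:=\lambda_1$, $\kappa:=\lambda_2-\lambda$, and
\[
D_t:=\kappa-t\lambda .
\]
On $\SM$ we have $K_{\SM}=13\lambda-2\delta$ and $\kappa=12\lambda-\delta$, so
\[
K_{\SM}+\alpha\delta=(2-\alpha)D_t,\qquad t=\frac{11-12\alpha}{2-\alpha}.
\]
We call $t$ the \emph{slope}; it increases as $\alpha$ decreases. The divisor $D_t$ is ample for $t<1$ \cite{CH}. The slopes corresponding to $\alpha_h$ and $\alpha_*$ are
\[
t_h=\frac{4(g-1)}{g-h},\qquad t_*=\frac{(g-1)(9g-2)}{2g^2}.
\]

Let $\cV\subset\cU_g$ be the largest open substack which is smooth and in which the complement of $\SM$ has codimension at least two. It is irreducible. Sections and isomorphisms of line bundles extend uniquely from $\SM$ to $\cV$. In particular, Mumford's relation $\lambda_m=\lambda+\binom m2\kappa$ holds on $\cV$, and $\kappa$ is the Deligne pairing $\langle\omega,\omega\rangle$ there.

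We use the following theorem of Luna \cite{Luna2}: if a reductive group $G$ acts on an affine variety, and a reductive subgroup $H\subset G$ fixes a point $x$, then $G\cdot x$ is closed if and only if the orbit of $x$ under the centralizer of $H$ is closed.

\section{Preliminaries on ribbons and linear series}\label{S:Prelim}

\subsection{Deformations of split ribbons}

Let $R=R(Y,N)$ be a split ribbon of type $h\leq g/7$, so that $\deg N\geq5h+1$. The dualizing sheaf of $R$ is the pull-back of $A:=K_Y\otimes N$, which has degree $g-1$. Thus
\begin{equation}\label{E:Sections}
\begin{aligned}
H^0(\omega_R)&=H^0(A)\oplus yH^0(K_Y),\\
H^0(\omega_R^2)&=H^0(A^2)\oplus yH^0(A\otimes K_Y).
\end{aligned}
\end{equation}
Let $\Gm$ act on $R$ so that $y$ has weight one. For $h=0$, the smoothness assertion in the next lemma is in \cite{ADLW}, and the characters in (4) are of the kind computed in \cite{AFS2}.

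\begin{lemma}[Local structure at a split ribbon]\label{L:Def}\hfill
\begin{enumerate}
\item $\Aut(R)$ is the automorphism group of the pair $(Y,N)$. It is $\GL_2/\mu_{g+1}$ if $h=0$, and an extension of $\Gamma$ by $\Gm$ if $h\geq1$.
\item $\cU_g$ is smooth at $R$, with tangent space $T=T_0\oplus T_+\oplus T_-$, where
\[
T_+=H^0(N^2),\qquad T_-=H^1(T_Y\otimes N^{-1}),
\]
and $T_0$ is the space of first-order deformations of $(Y,N)$, which vanishes if $h=0$. The weights of $\Gm$ on $T_0,T_+,T_-$ are $0,-2,1$.
\item $R$ belongs to $\cV$.
\item $\Gm$ has weight $-(g-h)$ on $\lambda|_R$, and weight zero on $D_{t_h}|_R$.
\end{enumerate}
\end{lemma}
\begin{proof}
An automorphism of $R$ which is trivial on $Y$ and on $N$ is given by a section of $T_Y\otimes N^{-1}$. This bundle has negative degree, which proves (1).

Let $S$ be the total space of $N$. The tangent complex of $R$ is $T_S|_R\to\cO_R(R)$. Pushed forward to $Y$ and decomposed into weight spaces, it becomes
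\[
N\oplus\cA\oplus(T_Y\otimes N^{-1})\longrightarrow N^2\oplus N,
\]
where $\cA$ is the Atiyah algebra of $N$. The differential maps $N$ isomorphically onto $N$, since $\partial_y(y^2)=2y$, and it kills the other summands. Hence $T=H^1(\cA)\oplus T_+\oplus T_-$, and the obstruction space is $H^1(N^2)=0$. This proves (2).

For (3), consider the family $y^2=f$ over the smooth space of triples $(Y',N',f)$, where $(Y',N')$ runs through a versal deformation of $(Y,N)$. A member of this family is stable unless $f$ vanishes to order at least three at some point. As $\deg N^2\geq2h+2$, this happens in codimension two. Suppose that the complement of $\SM$ had a divisorial component through $R$. It would be Cartier near $R$ by (2), so its preimage in the space of triples would be non-empty of codimension at most one. This is a contradiction.

Finally, a local generator $dx/y$ of $\omega_R$ has weight $-1$. The summands in \eqref{E:Sections} therefore have weights $-1,0$ and $-2,-1$, and their dimensions are $g-h,\,h$ and $2g-1-h,\,g+h-2$. So $\lambda$ has weight $-(g-h)$ and $\kappa$ has weight $-4(g-1)$, which gives (4).
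\end{proof}

\subsection{Weights of linear series}

In this section, $X$ is a smooth curve of genus $\gamma\geq1$. For a non-zero space $V$ of sections of a line bundle on $X$, let $d(V)$ be the degree of the subsheaf which $V$ generates. Clifford's theorem and Riemann--Roch give
\begin{equation}\label{E:Clifford}
d(V)\geq\dim V-1+\min(\gamma,\dim V-1).
\end{equation}
We call $V$ \emph{birational} if it maps $X$ birationally onto its image. The next lemma is a form of Castelnuovo's argument.

\begin{lemma}\label{L:Products}
Let $V$ be a birational series of dimension $n$, and let $U$ be any series of dimension $k$, with $1\leq k<n$. Then
\[
\dim V^2\geq2n-1+\min(\gamma,n-2),\qquad \dim UV\geq n+k-1+\min(\gamma,k-1).
\]
\end{lemma}
\begin{proof}
Let $s\in V$ be general and let $D$ be the moving part of its divisor. Write $h_D(U)$ for the number of conditions which $D$ imposes on $U$. The monodromy group of $D$ is the full symmetric group \cite[Chapter III, \S1]{ACGH}, so any $h_D(U)$ points of $D$ impose independent conditions on $U$, and likewise for $V$. Multiplying sections which separate points, we get
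\[
h_D(UV)\geq\min\bigl(d(V),\,h_D(U)+h_D(V)-1\bigr),
\]
and the same holds with $V$ in place of $U$. Now $h_D(V)=n-1$. We also have $h_D(U)=k$, since $D$ moves in a family of dimension $n-1$, whereas subdivisors of members of $|U|$ move in families of dimension at most $k-1$. As $sU$ and $sV$ vanish on $D$, it follows that
\[
\dim V^2\geq n+\min(d(V),2n-3),\qquad\dim UV\geq k+\min(d(V),n+k-2).
\]
The lemma follows from \eqref{E:Clifford}.
\end{proof}

Suppose that a curve is embedded by a series $V$, and that a basis $x_1,\ldots,x_n$ of $V$ has been assigned weights $\mu_1,\ldots,\mu_n$. Let $w_m$ be the largest total weight of a basis of $V^m$ consisting of monomials, and let $w_\infty:=\lim 2w_m/m^2$. Then $w_m$ is the largest weight of a non-zero Pl\"ucker coordinate of the $m$-th Hilbert point, and $w_\infty$ is the largest weight of a non-zero coefficient of the Chow form \cite[Proposition 2.11]{Mumford}.

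Now let $V$ be a complete very ample series of degree $d$ on $X$, and assume $\mu_1\geq\cdots\geq\mu_n$ and $\sum\mu_i=0$. We set
\[
V_i:=\langle x_1,\ldots,x_i\rangle,\qquad d_i:=d(V_i),\qquad a_i:=\mu_i-\mu_{i+1}\geq0,
\]
so that $\mu_n=-\frac1n\sum_{i<n}ia_i$. Let $\ell$ be the largest index such that $V_\ell$ is not birational. Since $\gamma\geq1$, we have $2\leq\ell<n$.

\begin{lemma}[Lower bounds for weights]\label{L:Weights}\hfill
\begin{enumerate}
\item For every $\beta\geq0$,
\[
w_\infty\geq\frac{d}{d+\beta}\sum_{i<n}a_i\Bigl(d_i+d_{i+1}+\beta-\frac{2(d+\beta)i}{n}\Bigr).
\]
\item We have $w_2\geq\sum_{i<n}a_i\bigl(Q_i-\frac{2i}{n}\dim V^2\bigr)$, where $Q_1\geq4$ and
\begin{align*}
Q_i&\geq2\dim V_i^2+i\geq5i-2&&\text{if }i\leq\ell,\\
Q_i&\geq4i-1+\min(\gamma,i-2)+\min(\gamma,i-1)&&\text{if }i>\ell.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we follow Gieseker; see \cite[\S4.B]{HM}. Choose an increasing sequence of indices from $1$ to $n$. For consecutive terms $i<j$ and $0\leq b\leq M$, the spaces $(V\cdot V_i^{M-b}V_j^b)^{M'}$ form an increasing chain in $V^{M'(M+1)}$. The series in parentheses is a very ample subseries of the sheaf it generates. For $M'\gg0$, its $M'$-th power is therefore complete, of dimension $M'(d+(M-b)d_i+bd_j)+1-\gamma$. This power is spanned by monomials of weight at least $M'((M-b)\mu_i+b\mu_j+\mu_n)$. Taking a monomial basis adapted to the chain, and letting first $M'$ and then $M$ tend to infinity, we obtain
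\[
w_\infty\geq\sum(d_j-d_i)(\mu_i+\mu_j)=\sum(d_i+d_j)(\mu_i-\mu_j)+2d\mu_n .
\]
For the sequences $(1,2,\ldots,n)$ and $(1,n)$, the right-hand side is $\sum a_i(d_i+d_{i+1}-2di/n)$ and $\sum a_i(d-2di/n)$ respectively. Average these with coefficients $\frac{d}{d+\beta}$ and $\frac{\beta}{d+\beta}$.

For (2), build a monomial basis along the chain $V_1^2\subset V_1V_2\subset V_2^2\subset\cdots\subset V^2$, adding monomials $x_jx_{i+1}$ with $j\leq i$ to pass from $V_i^2$ to $V_iV_{i+1}$, and then $x_{i+1}^2$ if necessary. Let $Q_i$ count the occurrences of $x_1,\ldots,x_i$ as factors of basis elements, with multiplicity. The weight of the basis is $\sum a_iQ_i+2\mu_n\dim V^2$, which is the stated expression.

Clearly $Q_i\geq\dim V_i^2+\dim V_iV_{i+1}$, so the bound for $i>\ell$ follows from Lemma \ref{L:Products}. Next, $x_{\ell+1}/x_1$ does not lie in the field generated by the ratios of elements of $V_\ell$. Hence $V_\ell^2\cap x_{\ell+1}V_\ell=0$, and the basis contains all of $x_1x_{\ell+1},\ldots,x_\ell x_{\ell+1}$. This gives $Q_i\geq2\dim V_i^2+i$ for $i\leq\ell$, and $\dim V_i^2\geq2i-1$ holds for any series on an integral curve. Finally, the monomials $x_1^2$, $x_1x_2$, $x_1x_{\ell+1}$ show that $Q_1\geq4$.
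\end{proof}

\section{Construction of $\cW$}\label{S:Construction}

If $\phi:\cW\to W$ is a good moduli space of an open substack of $\cU_g$, we define $\cW^+$ (resp.\ $\cW^-$) to be the set of points at which some local section of $\phi_*(j\lambda)$, with $j>0$ (resp.\ $j<0$), does not vanish. The goal of this section is the first part of Theorem \ref{T:Main}, in the following form.

\begin{theorem}\label{T:Construction}
Suppose $0\leq h\leq g/7$. There exist an open substack $\cW\subset\cV$, containing the split ribbons of type $h$ as closed points, and a good moduli space $\phi:\cW\to W\subset\Mb(\alpha_h)$, such that:
\begin{enumerate}
\item $W$ is a union of affine open sets $\{\sigma\neq0\}$, where $\sigma$ is a section of a multiple of $D_{t_h}$ on $\SM$. The preimage of such a set is the non-vanishing locus of $\sigma$ in $\cW$, and is the quotient stack of a smooth affine variety by a reductive group.
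\item The preimage of $W$ in $\Mb(\alpha_h\pm\epsilon)$ is the good moduli space of $\cW^\pm$.
\end{enumerate}
\end{theorem}

This will follow from Proposition \ref{P:Chart}, applied to the charts of Proposition \ref{P:Rational} and Proposition \ref{P:Ribbon}.

\subsection{Charts}

\begin{definition}[Chart]\label{D:Chart}
A \emph{chart of slope $t$} consists of a non-empty open substack $\cX\subset\cV$ of finite type, a presentation $\cX=[F/G]$ with $F$ a separated scheme and $G$ connected reductive, and a quasi-finite equivariant morphism $\iota:F\to P$ to a projective $G$-variety with an ample linearized line bundle $L$, such that:
\begin{enumerate}
\item $\iota^*L$ descends to a positive multiple of $D_t$ on $\cX$.
\item Every invariant section of a positive power of $L$, viewed as a rational section of a multiple of $D_t$, is regular on $\SM$ and vanishes on each prime divisor of $\SM$ disjoint from $\cX$.
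\end{enumerate}
A curve in $\cX$ is \emph{stable} (resp.\ \emph{polystable}) \emph{in the chart} if the corresponding orbit in $P$ is so.
\end{definition}

\begin{proposition}[Charts compute log canonical models]\label{P:Chart}
Suppose we are given a chart whose slope $t$ corresponds to $\alpha\in(0,1)$. Then there exist an open substack $\cW\subset\cX$, containing every curve polystable in the chart as a closed point, and a good moduli space $\cW\to W\subset\Mb(\alpha)$ satisfying (1) and (2) of Theorem \ref{T:Construction}, with $t,\alpha$ in place of $t_h,\alpha_h$.
\end{proposition}
\begin{proof}
The scheme $F$ is smooth and irreducible. Let $\tilde P$ be the normalization of $\overline{\iota(F)}$ in the function field of $F$. Then $G$ acts on $\tilde P$, the map $\tilde P\to P$ is finite, and $F\to\tilde P$ is an open immersion by Zariski's main theorem.

Let $x\in F$ have polystable image in $P$. The preimage of its orbit in $\tilde P$ is a finite union of orbits of equal dimension, so $x$ is polystable in $\tilde P$. Invariants separate disjoint closed invariant subsets of the semistable locus. Hence there is an invariant section $\sigma$ of a power of $L$ on $\tilde P$ which vanishes on $\tilde P\setminus F$ and not at $x$. The affine variety $\{\sigma\neq0\}$ is contained in $F$; let $\cW_\sigma\subset\cX$ be its quotient stack.

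The ring of invariants of $\tilde P$ is integral over that of $P$. Thus $\sigma$ satisfies a monic equation whose coefficients are invariants of positive degree on $P$. Since $\SM$ is normal, Definition \ref{D:Chart}(2) holds for $\sigma$ as well. In other words, $\sigma\in H^0(\SM,kD_t)$ for some $k>0$, and every prime divisor of $\SM$ on which $\sigma$ is not identically zero meets $\cW_\sigma$. On the other hand, $\cW_\sigma\setminus\SM$ has codimension at least two, because $\cW_\sigma\subset\cV$. So the smooth stacks $\cW_\sigma$ and $\{\sigma\neq0\}\subset\SM$ agree in codimension one, and for every integer $j$ we have
\begin{equation}\label{E:Local}
H^0(\cW_\sigma,j\lambda)=\bigcup_{n\geq0}\sigma^{-n}H^0(\SM,nkD_t+j\lambda).
\end{equation}
For $j=0$, this says that the good moduli space of $\cW_\sigma$ is the open set $W_\sigma:=\{\sigma\neq0\}$ of $\Mb(\alpha)$. Let $\cW$ and $W$ be the unions of the $\cW_\sigma$ and $W_\sigma$. The maps $\cW_\sigma\to W_\sigma$ are all defined by the sections of multiples of $D_t$, so they glue. The preimage of $W_\sigma$ is $\cW_\sigma$, since this is the whole non-vanishing locus of $\sigma$ in $\cX$. This proves (1).

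For (2), let $\mathcal S$ be the bigraded ring of sections on $\SM$ of the multiples of $D_{t'}$, for $t'$ in a small closed rational interval around $t$. For small $\eta>0$ and $\alpha'$ near $\alpha$, we can write
\[
(1+\eta)(K_{\SM}+\alpha'\delta)=K_{\SM}+(\alpha'-\eta(1-\alpha'))\delta+\eta(K_{\SM}+\delta).
\]
On the coarse space, the right-hand side is the sum of a klt log canonical divisor and a fixed ample divisor. Thus $\mathcal S$ is finitely generated \cite[Corollary 1.1.9]{BCHM}. The models $\Mb(\alpha')$ are the GIT quotients of $\Spec\mathcal S$ by $\Gm^2$, and the morphisms $\Mb(\alpha\pm\epsilon)\to\Mb(\alpha)$ are those given by variation of GIT \cite{Thaddeus}. Increasing $\alpha$ adds a positive multiple of $\lambda$ to $D_t$. Inverting $\sigma$ and using \eqref{E:Local}, we find that the preimage of $W_\sigma$ in $\Mb(\alpha\pm\epsilon)$ is
\[
\Proj\bigoplus_{j\geq0}H^0(\cW_\sigma,\pm j\lambda).
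\]
This is the good moduli space of $\cW_\sigma^\pm$.
\end{proof}

\subsection{The split rational ribbon}

The canonical map of the split rational ribbon is not an embedding, so we use its bicanonical model. We record the multiplication map as well, which lets us adjust the slope.

\begin{proposition}\label{P:Rational}
There is a chart of slope $t_0=4-4/g$ in which the split ribbon of type $0$ is polystable.
\end{proposition}
\begin{proof}
Let $\cX\subset\cV$ consist of the curves for which $\omega^2$ is very ample, $H^1(\omega^2)=0$, and the base locus of $\omega$ is finite. Let $F$ parametrize these curves together with bases of $H^0(\omega)$ and $H^0(\omega^2)$, each up to a scalar, and let $G=\PGL_g\times\PGL_{3g-3}$. Then $F$ is a $\PGL_g$-torsor over a scheme admitting a monomorphism to a Hilbert scheme of $\PP^{3g-4}$; in particular, it is separated and of finite type. Fix $m\geq2$ so large that $m$-th Hilbert points embed this Hilbert scheme. The two tensors
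\[
\textstyle\bigwedge^{(4m-1)(g-1)}\Sym^mH^0(\omega^2)\to\det H^0(\omega^{2m}),\qquad\Sym^2H^0(\omega)\to H^0(\omega^2)
\]
define an equivariant map $\iota$ from $F$ to a product $P$ of two projective spaces.

This map is quasi-finite. Indeed, the first tensor determines the embedded curve $C$. Suppose that two bases $(v_i)$, $(v_i')$ of $H^0(\omega_C)$ satisfy $v_i'v_j'=v_iv_j$ for all $i,j$. Since $\omega_C$ is generically generated by its sections, $v_i'=\varphi v_i$ for an element $\varphi$ of the total ring of fractions with $\varphi^2=1$. There are only finitely many such $\varphi$.

Both tensors are defined for every stable curve. An invariant polynomial of bidegree $(a,b)$ is therefore a regular section, on $\cX\cup\SM$, of
\begin{multline*}
a\Bigl(\lambda_{2m}-\frac{m(4m-1)}3\lambda_2\Bigr)+b\Bigl(\frac{\lambda_2}{3g-3}-\frac{2\lambda}g\Bigr)\\
=\frac{2am(m-1)}3D_{2+3/(2m)}+\frac b{3g-3}D_{5-6/g}.
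\end{multline*}
Since $2+\frac3{2m}<t_0<5-\frac6g$, we may choose $L=\cO(a,b)$ with $a,b>0$ so that this is a multiple of $D_{t_0}$. On the general member of any prime divisor of $\SM$, the base locus of $\omega$ is finite. If the divisor is disjoint from $\cX$, then $\omega^2$ is not very ample on this curve. As $\omega^{2m}$ is very ample, the first tensor vanishes there. So we have a chart.

The split rational ribbon $R$ lies in $\cX$ by Lemma \ref{L:Def}(3) and \eqref{E:Sections}. Let $\hat x$ be a corresponding point of the affine cone over $(P,L)$. The group $H=\Aut(R)\subset G$ is generated by the images of $\SL_2$ and $\Gm$, so it fixes $\hat x$ by Lemma \ref{L:Def}(4). As representations of $\SL_2$,
\[
H^0(\omega_R)=\Sym^{g-1}\CC^2,\qquad H^0(\omega_R^2)=\Sym^{2g-2}\CC^2\oplus\Sym^{g-3}\CC^2 .
\]
By Schur's lemma, the centralizer of $H$ in $G$ is one-dimensional, so its identity component is $\Gm\subset H$. The orbit of $\hat x$ under the centralizer is therefore finite, and $G\cdot\hat x$ is closed by Luna's theorem.
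\end{proof}

\subsection{Split ribbons of positive type}

\begin{lemma}[The canonical chart]\label{L:Canonical}
Let $\cX\subset\cV$ consist of the curves for which $\omega$ is very ample, $H^1(\omega^2)=0$, the map $\Sym^2H^0(\omega)\to H^0(\omega^2)$ is surjective, and the canonical model is either reduced or a scheme-theoretic intersection of quadrics. For each rational $u\in(0,1)$, the Chow point and the second Hilbert point define a chart on $\cX$ with $G=\PGL_g$, of slope
\[
t=4-\frac4g+u\,\frac{g-2}g .
\]
Up to a positive factor, the Hilbert--Mumford weight in this chart is $(1-u)w_\infty+uw_2$.
\end{lemma}
\begin{proof}
Let $F$ parametrize curves in $\cX$ with a basis of $H^0(\omega)$ up to a scalar. It admits a monomorphism to a Hilbert scheme of $\PP^{g-1}$, and is separated and of finite type. Suppose that two points of $F$ have the same Chow form and lie on the same quadrics. If both curves are reduced, they are equal. Otherwise, one is an intersection of quadrics, so it contains the other, and they are equal because their Hilbert polynomials agree. Thus $\iota$ is injective.

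The Chow form is the resultant of two sections of $\omega$, with values in $\langle\omega,\omega\rangle=\kappa$. It extends regularly over the general point of each prime divisor of $\SM$: a general section there defines a relative Cartier divisor, and the resultant is the norm of the second section along that divisor. The Pl\"ucker coordinates of the second Hilbert point are regular on $\SM$, with values in $\lambda_2$. An invariant of bidegree $(a,b)$ is thus a regular section of
\[
a\Bigl(\kappa-\frac{4(g-1)}g\lambda\Bigr)+b\Bigl(\lambda_2-\frac{6(g-1)}g\lambda\Bigr)=aD_{4-4/g}+bD_{5-6/g}.
\]
We take $L=\cO(a,b)$ with $u=b/(a+b)$. On $\Delta_i$ with $i\geq1$, the node is a base point of $\omega$, so the resultant vanishes identically. Since $g\geq4$, the general member of any other prime divisor is integral and non-hyperelliptic, so $\omega$ is very ample on it. This curve either lies in $\cX$, or has a non-surjective multiplication map, in which case its Pl\"ucker coordinates vanish. This verifies Definition \ref{D:Chart}(2).
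\end{proof}

\begin{proposition}\label{P:Ribbon}
If $1\leq h\leq g/7$, every split ribbon of type $h$ is polystable in the canonical chart of slope $t_h$.
\end{proposition}
\begin{proof}
Let $R=R(Y,N)$, and put $V=H^0(A)$, $U=H^0(K_Y)$, $r=\dim V=g-h$, and $\xi=(h-1)/r$. The slope $t_h$ corresponds to $u=\frac{4h(g-1)}{r(g-2)}$. The hypothesis $g\geq7h$ gives
\[
\frac hr\leq\frac16,\qquad\xi\leq\frac{g-7}{6g},\qquad0<u\leq\frac{2(g-1)}{3(g-2)}<1 .
\]
In particular $\frac{1-u}u\geq\frac{g-4}{2(g-1)}$, and therefore
\begin{equation}\label{E:Key}
(1-u)\,\frac{g-1}g>3u\xi .
\end{equation}

\emph{Step 1: $R$ belongs to $\cX$.} We have $R\in\cV$ by Lemma \ref{L:Def}, and $H^1(\omega_R^2)=0$ for degree reasons. Since $A$ is very ample and $K_Y$ is globally generated, $\omega_R$ is very ample. Lemma \ref{L:Products} shows that $V^2=H^0(A^2)$ and $UV=H^0(A\otimes K_Y)$, of dimensions $r(2+\xi)$ and $r(1+2\xi)$. So the multiplication map of $R$ is surjective.

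As $\deg A\geq2h+2$, the curve $Y$ is cut out by quadrics in $\Sym^2V$ \cite{SD}. These quadrics, together with $\Sym^2U$, define the scheme $\Spec_Y(\cO_Y\oplus U\otimes A^{-1})$. Let $M=\ker(U\otimes\cO_Y\to K_Y)$. The remaining quadrics through $R$ form the space $H^0(M\otimes A)\subset U\otimes V$, so it suffices to check that $M\otimes A$ is globally generated. If $h=1$, then $M=0$. If $h\geq2$ and $z\in Y$, the map $U\otimes H^0(A(-z))\to H^0(K_Y\otimes A(-z))$ is surjective by the base-point-free pencil trick, since $H^1(N(-z))=0$. Hence $H^1(M\otimes A(-z))=0$, as required.

\emph{Step 2: Reduction to $\SL(V)\times\SL(U)$.} By Lemma \ref{L:Def}(4), $\Gm$ fixes a lift of the point of $R$ to the affine cone. Its centralizer is generated by $\Gm$ and $\SL(V)\times\SL(U)$. By Luna's theorem and the Hilbert--Mumford criterion, it suffices to prove that $(1-u)w_\infty(R)+uw_2(R)>0$ for each non-trivial one-parameter subgroup of $\SL(V)\times\SL(U)$.

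Choose diagonalizing bases, and use the notation $V_i,d_i,a_i,\ell,Q_i$ of Lemma \ref{L:Weights} for the series $V$ on $Y$. Similarly, let $\nu_1\geq\cdots\geq\nu_h$ be the weights on $U$, let $U_j$ be the associated flag, and let $b_j=\nu_j-\nu_{j+1}$. We will bound the weight below by a linear combination of the $a_i$ and $b_j$ with positive coefficients.

\emph{Step 3: The Chow weight.} The cycle of $R$ is $2Y$. Lemma \ref{L:Weights}(1) with $\beta=1$ gives $w_\infty(R)\geq2\frac{g-1}g\sum a_ic_i$, where
\[
c_i=d_i+d_{i+1}+1-2i-\frac{2hi}r\geq\min(h,i-1)+\min(h,i)-\frac{2hi}r
\]
by \eqref{E:Clifford}. The right-hand side is concave in $i$, positive at $i=1$, and zero at $i=r$. So $c_i>0$ for $1\leq i<r$. If $i\leq\ell$, then $d_i\geq2(i-1)$ because $V_i$ is not birational, and $d_{i+1}\geq i+1$. Thus
\begin{equation}\label{E:ci}
c_i\geq\tfrac23\,i\qquad(i\leq\ell).
\end{equation}

\emph{Step 4: The Hilbert weight.} A monomial basis of $H^0(\omega_R^2)$ is the union of one for $V^2$ and one for $UV$. For $V^2$ we use Lemma \ref{L:Weights}(2). For $UV$, set
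\[
j(i)=1\quad(i\leq\ell),\qquad j(i)=\Bigl\lceil\frac{h(i-2)}{r-2}\Bigr\rceil\quad(\ell<i\leq r).
\]
This function is non-decreasing, $j(r)=h$, and $j(i)<i$ for $i>\ell$. Form a chain of spaces $V_iU_j$, starting from $V_1U_1$: increase $j$ one step at a time until it equals $j(i)$, then increase $i$ by one, and repeat. Every space in the chain satisfies $\dim V_iU_j\geq i+2(j-1)$. This is trivial for $j=1$, and follows from Lemma \ref{L:Products} otherwise.

Build a monomial basis along this chain, and compute its weight as in the proof of Lemma \ref{L:Weights}(2). The coefficient of $a_i$ is at least
\[
\dim V_iU_{j(i)}-(1+2\xi)i\geq2(j(i)-1)-2\xi i .
\]
For $j<h$, let $i$ be the first index with $j(i)>j$. Then $V_iU_j$ occurs in the chain, and the coefficient of $b_j$ is at least
\[
i+2(j-1)-\frac{(r+2h-2)j}h=i-2-\frac{(r-2)j}h>0 .
\]
Altogether, $w_2(R)$ is at least $\sum a_iq_i$ plus a combination of the $b_j$ with positive coefficients, where
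\[
q_i=Q_i-4i+2(j(i)-1)-4\xi i .
\]

\emph{Step 5: Positivity.} It remains to show that $2(1-u)\frac{g-1}gc_i+uq_i>0$ for $1\leq i<r$. If $i\leq\ell$, then $Q_i\geq4i$, so $q_i\geq-4\xi i$. In this case the claim follows from \eqref{E:Key} and \eqref{E:ci}.

If $i>\ell$, then $i\geq3$, and it is enough to prove $q_i\geq0$. For $h=1$ we have $\xi=0$ and $q_i\geq1$. Suppose $h\geq2$. If $i\leq h+1$, then $q_i\geq2i-4-4\xi i\geq\frac43i-4\geq0$. If $i\geq h+2$, then
\[
q_i\geq2h-3+\frac{2h(i-2)}{r-2}-4\xi i .
\]
The right-hand side is linear in $i$. It equals $1$ at $i=r$, and at $i=2$ it equals $2h-3-8\xi\geq2h-3-\frac{4(h-1)}{3h}>0$. Hence it is positive in between.
\end{proof}

\section{The fibers of the flip}\label{S:Fibers}

In this section, we prove parts (1)--(3) of Theorem \ref{T:Main}. Fix a split ribbon $R$ of type $h\leq g/7$, with image $w\in W$. Let $H=\Aut(R)$, let $T$ be as in Lemma \ref{L:Def}, and let $\chi$ be the character of $H$ on $\lambda|_R$. Let $T^\pm\subset T$ be the semistable loci for $\pm\chi$. By King's criterion \cite{King}, $z\in T^\pm$ if and only if $\pm\langle\chi,\rho\rangle\geq0$ for each one-parameter subgroup $\rho$ of $H$ such that $\lim_{s\to0}\rho(s)z$ exists. If the inequality is strict for all such non-trivial $\rho$, then $z$ is stable: it has finite stabilizer and its orbit is a fiber of $T^\pm\to T^\pm\git H$.

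\subsection{The Luna slice}

\begin{proof}[Proof of Theorem \ref{T:Main}(1)]
By Theorem \ref{T:Construction}(1), we may apply Luna's slice theorem \cite{Luna1} at $R$. It gives a smooth affine $H$-variety $\Sigma$ with a fixed point, and a diagram
\[
\xymatrix{
[T/H]\ar[d]&[\Sigma/H]\ar[l]\ar[r]\ar[d]&\cW\ar[d]^{\phi}\\
T\git H&\Sigma\git H\ar[l]\ar[r]&W
}
\]
with Cartesian squares and \'etale horizontal arrows, sending the fixed point to $0$ and to $R$. The line bundle $\lambda-\chi$ on $[\Sigma/H]$ has a section which is non-zero at the fixed point, so it is trivial after shrinking $\Sigma\git H$. Then $\cW^\pm$ and $T^\pm$ have the same preimage in $\Sigma$, and $W^\pm\to W$ and $T^\pm\git H\to T\git H$ have the same pull-back to $\Sigma\git H$.

These morphisms are isomorphisms over the image of the set of points of $T$ which are stable for the trivial character. A divisor in the normal variety $T^\pm\git H$ has a preimage containing a divisor, so smallness will follow if the complement of this set has codimension at least two. For $h\geq1$, the complement is $(T_0\oplus T_+)\cup(T_0\oplus T_-)$, and $\dim T_\pm\geq2$. For $h=0$, the weights \eqref{E:Weights} below show that a point $(f,e)$ is stable unless $e=0$ or $f$ vanishes to order at least four somewhere. Both conditions have codimension at least two.
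\end{proof}

Let $\cN\subset T$ be the null cone. The diagram identifies $\phi^{-1}(w)$ with $[\cN/H]$, so $\cN$ carries a family of curves, and
\[
E^\pm=(\cN\cap T^\pm)_{\mathrm{red}}\git H .
\]
For a one-parameter subgroup $\rho$ of $H$, let $T(\rho)$ be the sum of its positive weight spaces in $T$. By the Hilbert--Mumford criterion, $\cN$ is the union of the $T(\rho)$. The following lemma, an argument in the style of Pinkham \cite{Pinkham}, allows us to recognize the curves over $T(\rho)$.

\begin{lemma}\label{L:Recognize}
Let $\mathcal C\to T(\rho)$ be a $\Gm$-equivariant family of curves in $\cU_g$, whose central fiber is $R$ with the action $\rho$, and whose Kodaira--Spencer map at the origin is injective. Then $\mathcal C$ is the pull-back of the family over $T(\rho)\subset\cN$ by an equivariant automorphism of $T(\rho)$, whose differential is the Kodaira--Spencer map.
\end{lemma}
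\begin{proof}
The family over $\Sigma$ is versal, and $\Sigma\to T$ is \'etale. So the completion of $\mathcal C$ along its central fiber is induced by a formal map $T(\rho)\to T$. As $\Gm$ is linearly reductive, the map and the isomorphism of families can be chosen equivariantly. All weights on the source are positive, so the map is polynomial and its image lies in $T(\rho)$. Its differential is bijective, so it is an automorphism of $T(\rho)$. We now have two equivariant families over $T(\rho)$ with equivariantly isomorphic completions. They are isomorphic, since their modules of pluricanonical forms are the direct sums of the weight spaces of the completed modules.
\end{proof}

Apply the lemma to the subgroup $\Gm\subset H$ scaling $y$ and to its inverse, using the families of Definition \ref{D:Ribbon}. Each of $T_+$ and $T_-$ has a single weight, so the automorphism is linear. We conclude that the curve over $f\in T_+$ is the double cover $y^2=f$, and the curve over $e\in T_-$ is the ribbon with class $e$.

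\begin{proof}[Proof of Theorem \ref{T:Main}(2)]
The identity component of $H$ is $\Gm$, so $\cN=T_+\cup T_-$. By Lemma \ref{L:Def}, the weights of $\chi$ and $T_+$ are negative, while that of $T_-$ is positive. Therefore $\cN\cap T^+=T_+\setminus0$ and $\cN\cap T^-=T_-\setminus0$.
\end{proof}

\subsection{The hyperelliptic case}

Now let $h=0$. Choose an affine coordinate $x$ on $\PP^1$, and write a point of $T$ as $(f,e)$, where
\[
f=\sum_{a=0}^{2g+2}f_ax^a,\qquad e=\sum_{j=1}^{g-2}e_jx^{-j}y\,\partial_x .
\]
For a suitable choice of $x$, any one-parameter subgroup of $H$ scales $x$ and $y$ with weights $p\geq0$ and $q$; if $p>0$, we say that it is centered at the point $x=0$. The forms $x^idx/y$, $0\leq i<g$, are a basis of $H^0(\omega_R)$, so the weights are
\begin{equation}\label{E:Weights}
x^a:\ pa-2q,\qquad x^{-j}y\,\partial_x:\ q-p(j+1),\qquad\chi:\ \frac g2\bigl(p(g+1)-2q\bigr).
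\end{equation}
For $2\leq k\leq g-1$, let
\[
Z_k:=\{(f,e)\,:\,f_a=0\text{ for }a\leq2k,\ e_j=0\text{ for }j\geq k\}.
\]
This is $T(\rho)$ for $(p,q)=(4,4k+1)$, and it has dimension $2g+1-k$.

\begin{lemma}\label{L:Cusps}
The curve over a general point of $Z_k$ is a Weierstrass $A_{2k}$-curve.
\end{lemma}
\begin{proof}
Let $B$ be the coordinate ring of $Z_k$, and write $f=x^{2k+1}\tilde f$. Put $z=y/x^{k-1}$, and let $\tilde{\mathcal C}\to Z_k$ be the family of double covers $z^2=x^3\tilde f$ of arithmetic genus $g-k+1$. Let $\tilde\cO$ be its completed ring along the section $x=z=0$, and set
\[
x':=x+y\sum_{j<k}e_jx^{-j}=x+z\sum_{j<k}e_jx^{k-1-j}\in\tilde\cO .
\]
Then $(x',z)$ is a system of formal coordinates, in which the equation of $\tilde{\mathcal C}$ is $z^2$ plus terms of order at least three. By Weierstrass division, $\tilde\cO$ is free over $B[[x']]$ with basis $1,z$. The subring
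\[
B[[x']]+(x')^{k-1}\tilde\cO=B[[x']]\oplus(x')^{k-1}z\,B[[x']]
\]
has a $B$-free cokernel of rank $k-1$. The functions on $\tilde{\mathcal C}$ whose expansions lie in this subring define an equivariant flat family $\mathcal C\to Z_k$ of curves of arithmetic genus $g$.

Over $e=0$ this is the family $y^2=f$. Over $f=0$ it is the family of ribbons glued by $x\mapsto x'$, whose class is $e$ up to sign. So the central fiber is $R$, and the Kodaira--Spencer map is injective. Every fiber specializes to $R$, and hence lies in $\cU_g$. At a general point of $Z_k$, the fiber is smooth away from $x=0$, and its normalization is a double cover of $\PP^1$ ramified over $x=0$. There the functions $x'$ and $(x')^{k-1}z$ have orders $2$ and $2k+1$, so the singularity is of type $A_{2k}$. Now apply Lemma \ref{L:Recognize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}(3)]
Consider $T(\rho)$ for $\rho$ with weights $(p,q)$. If $p=0$, it is contained in $T_+$ or in $T_-\subset Z_{g-1}$. If $p>0$ and $q/p\leq2$, it is contained in $T_+$. If $q/p>2$, it is contained in $Z_k$ for $k=\min(\lceil q/p\rceil-1,g-1)$. Therefore
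\[
\cN=T_+\cup\bigcup_{k=2}^{g-1}H\cdot Z_k .
\]
Each $H\cdot Z_k$ is irreducible, and it is closed because $Z_k$ is invariant under a Borel subgroup.

As representations of $\SL_2$, the spaces $T_+$ and $T_-$ are the binary forms of degrees $2g+2$ and $g-3$. The center of $H$ acts on each by scalars, with signs as in the proof of part (2). So $T_+\cap T^-$ and $T_-\cap T^+$ are empty, and
\[
(T_+\cap T^+)\git H=\PP(T_+)\git\SL_2,\qquad(T_-\cap T^-)\git H=\PP(T_-)\git\SL_2
\]
are closed subvarieties of $E^+$ and $E^-$ respectively. (The second is empty if $g=4$.)

Let $\zeta=(f,e)$ be a general point of $Z_k$, and suppose that $\zeta$ has a limit under a non-trivial $\rho$. As $f$ and $e$ are non-zero, \eqref{E:Weights} shows that $p>0$ and $q\geq2p$, so $f$ vanishes to order at least four at the center of $\rho$. The center is therefore the original point $x=0$. Since $f_{2k+1}$ and $e_{k-1}$ are non-zero, the limit exists precisely when
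\begin{equation}\label{E:Interval}
k\leq q/p\leq k+\tfrac12 .
\end{equation}
The sign of $\langle\chi,\rho\rangle$ is that of $\frac{g+1}2-\frac qp$, so there are four cases.
\begin{itemize}
\item If $2k<g$, then $\zeta$ is stable in $T^+$, and $\zeta\notin T^-$.
\item If $2k=g$, then $\zeta\in T^+\setminus T^-$. For $q/p=k+\frac12$ we have $\langle\chi,\rho\rangle=0$, and the limit of $\zeta$ lies in $T_+$. Thus $Z_k\cap T^+$ maps into $\PP(T_+)\git\SL_2$.
\item If $2k=g+1$, then $\zeta\in T^-\setminus T^+$. For $q/p=k$ we have $\langle\chi,\rho\rangle=0$, and the limit of $\zeta$ lies in $T_-$. Thus $Z_k\cap T^-$ maps into $\PP(T_-)\git\SL_2$.
\item If $2k>g+1$, then $\zeta$ is stable in $T^-$, and $\zeta\notin T^+$.
\end{itemize}
In the first and last cases, let $E_k$ be the image of $H\cdot Z_k$ in the corresponding quotient. Since $\zeta$ determines the point $x=0$, we have $\dim H\cdot Z_k=2g+2-k$, and so $\dim E_k=2g-2-k$. By \eqref{E:Interval}, $\zeta$ lies in no $H\cdot Z_l$ with $l\neq k$, and it does not lie in $T_+$. A general point of $T_+$ is stable in $T^+$ and lies in no $H\cdot Z_k$. So there are no containments among the $E_k$ and $\PP(T_+)\git\SL_2$. Finally, $2(g-1)>g+1$ and $T_-\subset Z_{g-1}$, so $\PP(T_-)\git\SL_2\subset E_{g-1}$. Together with Lemma \ref{L:Cusps}, this completes the proof.
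\end{proof}

\section{Classification of the flips meeting $M_g$}\label{S:Classification}

Theorem \ref{T:Classification} rests on the following stability statement.

\begin{proposition}\label{P:Smooth}
Let $C$ be a smooth curve of genus $g$ which lies in no $B_h$ with $h\leq g/7$. Then $C$ is stable in the canonical chart of slope $t_*$. In particular, $[C]$ is not in the stable base locus of $D_{t_*}$.
\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{T:Classification}, assuming Proposition \ref{P:Smooth}]
Let $t<t_*$ be the slope corresponding to $\alpha$. If $t_h\leq t$, then $\frac4{g-h}<\frac9{2g}$, so $h<g/9$.

Suppose $[C]\in B_h$ with $h\leq g/7$. Then $C$ is the curve over a point of $T_+$, for some split ribbon of type $h$. So $C$ lies in $\cW$ but not in $\cW^-$. By Theorem \ref{T:Construction}(1), some section $\sigma$ of a multiple of $D_{t_h}$ is non-zero at $C$. If $t>t_h$, and a section $\tau$ of a multiple of $D_t$ were non-zero at $C$, then a suitable ratio $\tau^a/\sigma^b$ would be a section of a negative multiple of $\lambda$ on $\cW_\sigma$, non-zero at $C$. This contradicts $C\notin\cW^-$. Thus $[C]$ lies in the stable base locus of $D_t$ if $t>t_h$, and does not if $t=t_h$.

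Now suppose that $[C]\in M_g$ lies in no $B_h$ with $t_h\leq t$. Then $[C]$ is outside the stable base locus of $D_{t'}$ for some $t'>t$. Indeed, we take $t'=t_h$ if $[C]\in B_h$ with $h\leq g/7$, and $t'=t_*$ otherwise. The divisor $D_t$ is a positive combination of $D_{t'}$ and the ample divisor $D_{-2}$. So the sections of a multiple of $D_t$ embed a neighborhood of $[C]$, and the birational map $\Mb\dashrightarrow\Mb(\alpha)$ is a local isomorphism there. This proves (1) and (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Smooth}]
The curve $C$ is not hyperelliptic, so it lies in the canonical chart by Noether's theorem. The slope $t_*$ corresponds to $u=\frac{g-1}{2g}$. Apply Lemma \ref{L:Weights} to $V=H^0(\omega_C)$, with $\beta=4$. Here $n=\gamma=g$, $d=2g-2$ and $\dim V^2=3g-3$, and our choices give $(1-u)\frac d{d+4}=u$. Hence
\[
(1-u)w_\infty+uw_2\geq u\sum_{i<g}a_in_i,\qquad n_i:=d_i+d_{i+1}+Q_i-10i+4+\frac{2i}g .
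\]
We must show that $n_i>0$ for $1\leq i<g$.

Each $V_i$ generates a special line bundle and $C$ is not hyperelliptic, so Clifford's theorem gives $d_i\geq2i-1$ for $1<i<g$. Since $d_g=2g-2$, we have $d_{i+1}+2i/g>2i+1$ for all $1\leq i<g$. Therefore
\begin{equation}\label{E:ni}
n_i>d_i+Q_i-8i+5 .
\end{equation}
If $i>\ell$, then $d_i\geq2i-1$ and $Q_i\geq6i-4$. If $i\leq\ell$ and $d_i\geq3(i-1)$, we use $Q_i\geq5i-2$. In both cases, \eqref{E:ni} gives $n_i>0$.

The remaining case is $i\leq\ell$ and $d_i<3(i-1)$. Then $i\geq2$, and $V_i$ maps $C$ with degree two onto its image. Up to a fixed divisor, $V_i$ is thus the pull-back of a birational series on a curve $Y$ of some genus $h$, and $7h\geq g+1$ by hypothesis. By \eqref{E:Clifford},
\[
d_i\geq2(i-1)+2\min(h,i-1).
\]
Our assumption on $d_i$ forces $i\geq h+2$. Hence $d_{i+1}\geq d_i\geq2(i-1+h)$, and $d_i\leq2g-2$ gives $i\leq g-h$. In particular, $2h<g$. Lemma \ref{L:Products}, applied on $Y$, shows that $\dim V_i^2\geq2i-1+h$, so that $Q_i\geq5i-2+2h$. We conclude that
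\[
n_i\geq6h-2-i\Bigl(1-\frac2g\Bigr)\geq7h-g-\frac{2h}g>0 .
\]
This proves stability. The last assertion follows from Definition \ref{D:Chart}(2).
\end{proof}

\begin{thebibliography}{ADLW}

\bibitem[Al]{Alper} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[AFS1]{AFS1} J.~Alper, M.~Fedorchuk and D.~I.~Smyth, \emph{Finite Hilbert stability of (bi)canonical curves}, Invent. Math. \textbf{191} (2013).

\bibitem[AFS2]{AFS2} J.~Alper, M.~Fedorchuk and D.~I.~Smyth, \emph{Singularities with $\Gm$-action and the log minimal model program for $\Mb$}, J. Reine Angew. Math. \textbf{721} (2016).

\bibitem[AFSW]{AFSW} J.~Alper, M.~Fedorchuk, D.~I.~Smyth and F.~van der Wyck, \emph{Log minimal model program for the moduli space of stable curves: the second flip}, arXiv:1308.1148; published in three parts as \emph{Second flip in the Hassett--Keel program} (2017).

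\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[ADLW]{ADLW} K.~Ascher, K.~DeVleming, Y.~Liu and X.~Wang, \emph{Hassett--Keel program in genus four}, arXiv:2504.20312.

\bibitem[Ba]{Barja} M.~A.~Barja, \emph{On the slope of bielliptic fibrations}, Proc. Amer. Math. Soc. \textbf{129} (2001).

\bibitem[BE]{BE} D.~Bayer and D.~Eisenbud, \emph{Ribbons and their canonical embeddings}, Trans. Amer. Math. Soc. \textbf{347} (1995).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[CLV]{CLV} S.~Cacciola, A.~F.~Lopez and F.~Viviani, \emph{Moriwaki divisors and the augmented base loci of divisors on the moduli space of curves}, Michigan Math. J. \textbf{65} (2016).

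\bibitem[CJL]{CJL} S.~Casalaina-Martin, D.~Jensen and R.~Laza, \emph{Log canonical models and variation of GIT for genus 4 canonical curves}, J. Algebraic Geom. \textbf{23} (2014).

\bibitem[CH]{CH} M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988).

\bibitem[CS]{CS} M.~Cornalba and L.~Stoppino, \emph{A sharp bound for the slope of double cover fibrations}, Michigan Math. J. \textbf{56} (2008).

\bibitem[FS]{FS} M.~Fedorchuk and D.~I.~Smyth, \emph{Alternate compactifications of moduli spaces of curves}, Handbook of Moduli, Vol.~I, 2013; arXiv:1012.0329.

\bibitem[Fo]{Fong} L.-Y.~Fong, \emph{Rational ribbons and deformation of hyperelliptic curves}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem[HM]{HM} J.~Harris and I.~Morrison, \emph{Moduli of curves}, Springer, 1998.

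\bibitem[HH1]{HH1} B.~Hassett and D.~Hyeon, \emph{Log canonical models for the moduli space of curves: the first divisorial contraction}, Trans. Amer. Math. Soc. \textbf{361} (2009).

\bibitem[HH2]{HH2} B.~Hassett and D.~Hyeon, \emph{Log minimal model program for the moduli space of stable curves: the first flip}, Ann. of Math. \textbf{177} (2013).

\bibitem[HL]{HL} D.~Hyeon and Y.~Lee, \emph{Log minimal model program for the moduli space of stable curves of genus three}, Math. Res. Lett. \textbf{17} (2010).

\bibitem[Ki]{King} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994).

\bibitem[LZ]{LZ} X.~Lu and K.~Zuo, \emph{On the slope conjecture of Barja and Stoppino for fibred surfaces}, arXiv:1504.06276.

\bibitem[Lu1]{Luna1} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).

\bibitem[Lu2]{Luna2} D.~Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. \textbf{29} (1975).

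\bibitem[MS]{MS} I.~Morrison and D.~Swinarski, \emph{Gr\"obner techniques for low-degree Hilbert stability}, Exp. Math. \textbf{20} (2011).

\bibitem[Mu]{Mumford} D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math. \textbf{23} (1977).

\bibitem[Pi]{Pinkham} H.~Pinkham, \emph{Deformations of algebraic varieties with $\Gm$ action}, Ast\'erisque \textbf{20} (1974).

\bibitem[SD]{SD} B.~Saint-Donat, \emph{Sur les \'equations d\'efinissant une courbe alg\'ebrique}, C. R. Acad. Sci. Paris \textbf{274} (1972).

\bibitem[Sm]{Smyth} D.~I.~Smyth, \emph{Towards a classification of modular compactifications of $\mathcal M_{g,n}$}, with an appendix by J.~Hall, arXiv:0902.3690.

\bibitem[TV]{TV} L.~Tasin and F.~Viviani, \emph{The Hassett--Keel program via $\Theta$-stability}, arXiv:2608.14099.

\bibitem[Th]{Thaddeus} M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. \textbf{9} (1996).

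\bibitem[Xi]{Xiao} G.~Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. \textbf{276} (1987).

\end{thebibliography}
\end{document}
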